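\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\w}{\mathsf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\haf}{\tfrac12}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[The Weyl bound over number fields]
{Twisted horocycle averages and the Weyl bound for triple product
and Rankin--Selberg $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
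We prove the Weyl bound for the central values of triple product, Rankin--Selberg and standard $L$-functions on $PGL_2$ over an arbitrary number field. One cuspidal representation varies. Its parameters may grow independently at all the real and complex places, and at finitely many fixed primes. The main tools are the uniqueness of invariant trilinear functionals and an $L^4$ estimate for twisted horocycle averages of a fixed automorphic function.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of central values of $L$-functions attached to $PGL_2$ over a number field. The convexity principle bounds such a value by the power $1/4$ of the analytic conductor. A bound by the power $1/6$ is called a \emph{Weyl bound}.

Over $\bQ$, and in the spectral aspect, the Weyl bound is known for standard $L$-functions \cite{Iv}, for Rankin--Selberg $L$-functions \cite{JM}, \cite{LLY}, and for triple product $L$-functions \cite{BJN}. The proofs rely on the Kuznetsov formula. We prove all three bounds over every number field, by an argument which uses no trace formula and treats real, complex and finite places alike. We describe the idea first and then state the results.

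\subsection{Periods and test vectors}
Let $\phi_1,\phi_2$ be fixed cusp forms on an automorphic space $X$, and let $\varphi$ be a unit vector in a varying cuspidal representation $\pi$ of conductor $C$. Invariant trilinear functionals are unique up to a scalar. Hence the squared absolute value of the period of any three vectors is the product of a local integral and a constant, and the constant is essentially the triple product $L$-value. For a suitable group element $\sigma$, the local integral attached to $\phi_1,\sigma\phi_2,\varphi$ has size $C^{-1}$. The period is bounded, so this gives the convexity bound.

We replace each $\phi_i$ by its \emph{twisted horocycle average}
\[
A_R\phi_i(x)=|R|^{-1/2}\int b(t/R)\,\psi(-t)\,\phi_i\big(x\mat1t01\big)\,dt ,
\]
where $\psi$ is an additive character and $b$ is a fixed Schwartz function. The proof rests on two facts.

The first is local. As long as $|R|$ is at most a small multiple of $C^{1/3}$, averaging and a suitable choice of $\varphi$ increase the local integral from $C^{-1}$ to $|R|\,C^{-1}$ (Lemma \ref{lem-test}).

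The second is global: $\|A_R\phi_i\|_{L^4(X)}\ll|R|^\eps$ (Proposition \ref{prop-L4}). The reason is that translation by a lower triangular matrix preserves the $L^4$ norm, while it bends the phase $\psi(-t)$. The resulting two-parameter family of phases has the curvature needed for the classical $L^4$ argument of Fourier restriction theory.

By H\"older's inequality the period of $A_R\phi_1$, $\sigma A_R\phi_2$ and $\varphi$ is still $O(C^\eps)$. Thus we save $C^{1/3}$ over the convexity bound.

\subsection{Triple product $L$-functions}
Let $F$ be a number field with ring of ad\`eles $\bA$. Fix a finite set $S$ of places which contains the archimedean ones. We denote by $\mathcal F_S$ the set of cuspidal automorphic representations of $PGL_2(\bA)$ which are unramified outside $S$.

Let $C(\pi)=\prod_{v\in S}C(\pi_v)$ be the analytic conductor of $\pi\in\mathcal F_S$. If $\pi_v$ has spectral parameter or weight of size $T\ge1$, then $C(\pi_v)\asymp T^2$ at a real place and $C(\pi_v)\asymp T^4$ at a complex place. At a finite place $C(\pi_v)$ is the norm of the conductor. We write $L$-functions without their archimedean factors.

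For fixed $\pi_1$ and $\pi_2$, the conductor of $\pi_1\otimes\pi_2\otimes\pi$ is of order $C(\pi)^4$. The following theorem is therefore the Weyl bound.

\begin{theorem}\label{thm-1}
Let $\pi_1,\pi_2$ be fixed cuspidal automorphic representations of $PGL_2(\bA)$. For every $\eps>0$ and every $\pi\in\mathcal F_S$,
\[
L(\haf,\pi_1\otimes\pi_2\otimes\pi)\ll C(\pi)^{2/3+\eps}.
\]
The implied constant depends only on $F$, $S$, $\pi_1$, $\pi_2$ and $\eps$.
\end{theorem}

There is no condition on the local types of the three representations, on their joint ramification, or on the relative sizes of the numbers $C(\pi_v)$. For example, for Hilbert newforms of fixed level and weight $(k_1,\dots,k_n)$ the bound is $(k_1\cdots k_n)^{4/3+\eps}$. For Hecke--Maass forms of fixed level and spectral parameter $T\geq1$ over an imaginary quadratic field it is $T^{8/3+\eps}$.

\subsection{Rankin--Selberg and standard $L$-functions}
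We can also replace one or both of the fixed cusp forms by an Eisenstein series. An Eisenstein series is not in $L^4(X)$, so we cut it into pieces according to the height in the cusp. The $L^4$ estimate holds for pieces of height at most $|R|$, and unfolding is sufficient for the others.

\begin{theorem}\label{thm-2}
Let $\pi_1$ be a fixed cuspidal automorphic representation of $PGL_2(\bA)$. For every $\eps>0$ and every $\pi\in\mathcal F_S$,
\[
L(\haf,\pi_1\otimes\pi)\ll C(\pi)^{1/3+\eps},
\qquad
L(\haf,\pi)\ll C(\pi)^{1/6+\eps}.
\]
The implied constants depend only on $F$, $S$, $\eps$ and, in the first bound, on $\pi_1$.
\end{theorem}

\subsection{Remarks}

\subsubsection{Scope}
The constants depend on $S$. So the theorems cover the spectral, weight and depth aspects jointly, but they say nothing about a large prime level. We consider only trivial central characters and the central point. A bound towards the Ramanujan conjecture is used for the convergence of local integrals, and it does not affect the exponents.

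\subsubsection{Historical remarks}
Bernstein and Reznikov \cite{BR} proved the first subconvex bound for triple products in the spectral aspect. In our notation it is $C^{5/6+\eps}$, over $\bQ$. Blomer, Jana and Nelson \cite{BJN} reached $C^{2/3+\eps}$, again over $\bQ$. Adve et al.\ \cite{A} obtained the corresponding bound for periods of two holomorphic forms on any compact hyperbolic surface. For results on triple products in the level aspect, see Hu \cite{Hu} and Miao--Zhang \cite{MZ}. The spectral aspect of Theorem \ref{thm-2} over $\bQ$ is due to Jutila--Motohashi \cite{JM} and Lau--Liu--Ye \cite{LLY} for the first bound, and to Ivi\'c \cite{Iv} for the second.

Over a general number field, subconvexity for these $L$-functions goes back to Michel and Venkatesh \cite{MV}, with a small saving. Cubic moments give Weyl-type bounds for certain families of standard $L$-functions over number fields \cite{Ne}, \cite{BFW}. To our knowledge, none of the three bounds above was known over an arbitrary number field, even for $\pi$ of level one.

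\subsubsection{Origin of the techniques}
The use of uniqueness, together with test vectors which select a short spectral window, is due to Bernstein and Reznikov \cite{BR}, \cite{Re}. The $L^4$ norms of vectors in a fixed representation appear in connection with triple products in \cite{BR} and \cite{A}. Twisted horocycle averages were applied to periods by Venkatesh \cite{Ve}, and our local computation is in the spirit of the orbit method of \cite{NV}. The treatment of the fourth power in Section \ref{sec-L4} is the argument of Fefferman, Carleson--Sj\"olin and H\"ormander (see \cite{Ho}).

\medskip
Section \ref{sec-reps} collects the facts we need from representation theory and states the lemma on test vectors. Section \ref{sec-L4} contains the $L^4$ estimate. Theorems \ref{thm-1} and \ref{thm-2} are proved in Sections \ref{sec-triple} and \ref{sec-RS}. The lemma on test vectors is proved in the appendix.

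\section{Representations of $PGL_2$}\label{sec-reps}

\subsection{Notation}
We enlarge $S$ so that $F/\bQ$, $\pi_1$ and $\pi_2$ are unramified outside $S$. Implied constants may depend on $F,S,\pi_1,\pi_2,\eps$, and the value of $\eps$ may change from line to line.

Let $\psi$ be the standard character of $F\backslash\bA$, so that $\psi(x)=e^{2\pi i\operatorname{tr}x}$ at an archimedean place. Let $k=F_v$ with $v\in S$. We write $|\cdot|$ for the \emph{normalized} absolute value. For $k=\bC$ this is the square of the usual one; in all cases $|x+y|\le2|x|+2|y|$. The measure $dx$ is self-dual and $d^\times y=dy/|y|$. Outside $S$, maximal compact subgroups have volume one. On a product of local fields, $|\cdot|$ is the product of the absolute values.

In $G=PGL_2(k)$ we put
\[
n(x)=\mat1x01,\quad \bar n(x)=\mat10x1,\quad a(y)=\mat y001,\quad \w=\mat0110 .
\]
We denote by $N$ the upper unipotent subgroup, by $K$ the standard maximal compact subgroup, and by $\|g\|$ a norm of $\Ad(g)$. The principal series $I(\chi)$ consists of the smooth functions with $f(n(x)a(y)g)=\chi(y)|y|^{1/2}f(g)$.

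By a \emph{representation} of $G$ we mean the space of smooth vectors of an irreducible unitary representation which is either square-integrable, or equal to $I(\chi)$ with $|\chi|=|\cdot|^s$ and $-\frac7{64}\le s\le\frac7{64}$. All local components of cusp forms are of this kind \cite{BB}. Uniformly in such representations,
\begin{equation}\label{decay}
\langle gv,v'\rangle\ll\Xi(g)^{3/4}\,\mathcal S(v)\,\mathcal S(v'),
\end{equation}
where $\mathcal S$ is a Sobolev norm of fixed order and $\Xi$ is the Harish-Chandra function \cite[\S2]{MV}. At a finite place, Sobolev norms weight a vector by a power of the norm of its level. Recall that $\Xi^p$ is integrable for $p>2$.

\subsection{The Kirillov model}\label{sec-kirillov}
Every representation has a realization in $L^2(k^\times,d^\times y)$ which contains $C_c^\infty(k^\times)$, and in which
\[
(n(x)W)(y)=\psi(xy)W(y),\qquad (a(y')W)(y)=W(yy')
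\]
(see \cite{JL}, \cite{JS}). The Whittaker function of the vector $W$ is $g\mapsto(gW)(1)$. If $f\in I(\chi)$ and $f(\w n(t))$ is a Schwartz function of $t$, then the Jacquet integral assigns to $f$ the Kirillov function
\begin{equation}\label{jacquet}
y\longmapsto\chi(y)^{-1}|y|^{1/2}\int_kf(\w n(t))\,\psi(-yt)\,dt .
\end{equation}

Fix $u\in C_c^\infty(k^\times)$ which equals $1$ near $y=1$. Fix also a non-zero even function $\beta\ge0$ in $C_c^\infty(k)$, supported in $|s|\le1$. At a finite place we take for $\beta$ the indicator function of the ring of integers $\fo$. Define $b$ by $\beta(s)=\int b(t)\psi(st)\,dt$. For $R\in k^\times$, put
\[
A_R=|R|^{-1/2}\int_kb(t/R)\,\psi(-t)\,n(t)\,dt .
\]
We regard $u$ as a vector in every representation. For large $|R|$ we have
\begin{equation}\label{vR}
A_Ru=v_R,\qquad\text{where}\quad v_R(y)=|R|^{1/2}\beta\big(R(y-1)\big).
\end{equation}

\subsection{Trilinear functionals}
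For vectors $v_i$ in three representations $\tau_i$, set
\[
\cI(v_1,v_2,v_3)=\int_G\langle gv_1,v_1\rangle\langle gv_2,v_2\rangle
\overline{\langle gv_3,v_3\rangle}\,dg .
\]
The integral converges by \eqref{decay}. We use the same definition when $G$ is the compact inner form of $PGL_2(k)$ and the $\tau_i$ are irreducible.

The space of continuous invariant functionals on $\tau_1\otimes\tau_2\otimes\bar\tau_3$ has dimension at most one \cite{Pr}, \cite{Lo}. The polarization of $\cI$ is invariant in each of its two arguments. Hence
\begin{equation}\label{unique}
\cI(v_1,v_2,v_3)=c\,|\ell(v_1\otimes v_2\otimes\bar v_3)|^2
\end{equation}
for an invariant functional $\ell$ and a constant $c$.

Let $G$ be split and $f\in I(\chi)$. The local Rankin--Selberg integral is
\[
\Psi(W_1,f,W_3)=\int_Kf(\kappa)\int_{k^\times}(\kappa W_1)(y)\,\overline{(\kappa W_3)(y)}\,
\chi(y)|y|^{-1/2}\,d^\times y\,d\kappa .
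\]
The next lemma is essentially \cite[Lemma 3.4.2]{MV}. We recall the proof, since we do not assume temperedness.

\begin{lemma}\label{lem-MV}
If one of the $\tau_i$ is a principal series, then $\cI$ is not identically zero. If $\tau_2=I(1)$, with the norm defined by \eqref{jacquet}, then $\cI(W_1,f,W_3)=c\,|\Psi(W_1,f,W_3)|^2$ with $c>0$ depending only on $k$.
\end{lemma}

\begin{proof}
Each representation is isomorphic to its conjugate, so we may assume that $\tau_2=I(\chi)$. Its matrix coefficients are $\int_Kf(\kappa'g)f'(\kappa')\,d\kappa'$, with $f'\in I(\chi^{-1})$. Insert one of them in place of the second factor of $\cI$, and write $\kappa'g=n(x)a(y)\kappa$. The multiple integral converges absolutely by \eqref{decay}, which also holds for $|f|$ and $|f'|$.

By Parseval's identity, the integral over $x$ equals
\[
\int_{k^\times}(\kappa W_1\cdot\overline{\kappa W_3})(yt)\,
(\overline{\kappa'W_1}\cdot\kappa'W_3)(t)\,|t|^{-1}d^\times t .
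\]
This is integrated against $f(\kappa)f'(\kappa')\chi(y)|y|^{-1/2}d^\times y$. After the substitution $y\mapsto y/t$ we get $c\,\Psi(W_1,f,W_3)\Psi(W_3,f',W_1)$. Both factors are non-zero for suitable $f$ and $f'$ if $W_1=W_3\neq0$ is supported close to $1$. For the second claim take $f'=\bar f$.
\end{proof}

\subsection{Test vectors}
Let $G$ be $PGL_2(k)$ or its compact inner form. Fix representations $\tau_1,\tau_2$ and non-zero vectors $u_i\in\tau_i$. In the split case we take $u_1=u_2=u$. In the compact case, the conductor of a representation is that of its Jacquet--Langlands transfer.

\begin{lemma}\label{lem-test}
There is a constant $C_0$ with the following property. Let $\tau$ be a representation such that $\cI$ is not identically zero for $\tau_1,\tau_2,\tau$. Then there exist $\sigma\in G$, a unit vector $W\in\tau$ and an operator $A$ such that:
\begin{enumerate}
\item if $C(\tau)\le C_0$, then $A$ is the identity; otherwise $G$ is split and $A=A_R$, where $|R|\ge1$, $|R|\asymp C(\tau)^{1/3}$ and \eqref{vR} holds;
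\item $|\cI(Au_1,\sigma Au_2,W)|\gg C(\tau)^{-2/3}$;
\item $\|\sigma\|$ and every fixed Sobolev norm of $W$ are $\ll C(\tau)^{O(1)}$.
\end{enumerate}
\end{lemma}

We prove this in Appendix \ref{app}.

\subsection{Values at the edge of the critical strip}
A superscript $S$ means that the Euler factors at $S$ are omitted. By \cite{BB}, omitting them changes each of our central values by a factor $\asymp1$. Let $\lambda_\pi(\fm)$ be the normalized Hecke eigenvalues of $\pi$. We will use the standard bounds (see \cite{Br})
\begin{equation}\label{edge}
L^S(1,\Ad\pi)\ll C(\pi)^\eps,\qquad
\sum_{(\fm,S)=1}\frac{|\lambda_\pi(\fm)|^2}{N\fm^{1+\eps}}\ll C(\pi)^\eps .
\end{equation}

\section{Twisted horocycle averages}\label{sec-L4}

\subsection{The fourth moment}
Let $B$ be a quaternion algebra over $F$, let $\mathbf G=PB^\times$, and let $X=\mathbf G(F)\backslash\mathbf G(\bA)$ with its invariant probability measure. Let $S_1\subset S$ be a non-empty set of places at which $B$ splits, and put $k_1=\prod_{v\in S_1}F_v$. For $R\in k_1^\times$ with all $|R_v|\ge1$, the operator $A=\prod_{v\in S_1}A_{R_v}$ acts on functions on $X$ by right translations.

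Fix a compact neighborhood $U=U_\infty\times U_f$ of the identity in $PGL_2(k_1)$, whose non-archimedean part $U_f$ is a subgroup. For a smooth $U_f$-invariant function $\phi$ on $X$, put
\[
\phi^*(x)=\sup_{p\in U}\max_D|D\phi(xp)| .
\]
Here $D$ runs over the monomials of degree at most $3[F:\bQ]$ in a basis of the Lie algebra of the archimedean part of $PGL_2(k_1)$.

\begin{proposition}\label{prop-L4}
Let $H\in k_1^\times$ satisfy $1\le|H_v|\le|R_v|$ for all $v\in S_1$. Suppose that
\begin{equation}\label{hyp}
\int_{\{t:\ |t_v|\le|H_v|\}}\phi^*(xn(t))\,dt\le|H|^{1/2}
\qquad\text{for all }x\in X .
\end{equation}
Then $\|A\phi\|_{L^4(X)}\ll_U|R|^\eps$.
\end{proposition}

A fixed cusp form satisfies \eqref{hyp} with $H=1$, up to a constant factor. Other values of $H$ are needed only for Eisenstein series.

\subsection{Proof of Proposition \ref{prop-L4}}
We write $b$ for the product of the local functions $b$, and we fix a small $\delta>0$. By a partition of unity, $b=\sum_jb_j(\,\cdot-s_j)$, where each $b_j$ is supported in $\{|s_v|\le\delta\}$ and the $b_j$ are summable in every smooth norm. Translating $b_j$ by $s_j$ multiplies the corresponding operator on the left by $\psi(-Rs_j)n(Rs_j)$, which is an isometry of $L^4(X)$. So we may assume that $b$ itself is supported in $\{|s_v|\le\delta\}$.

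\subsubsection{Bending the phase}
Let $\alpha,\eta\in k_1$ satisfy $|\alpha_v-1|,|\eta_v|\le\delta$, and put $p=\mat10{\eta/R}\alpha$. Multiplying matrices, we find that
\[
p\,n\Big(\frac{R\alpha s}{1-\eta s}\Big)=n(Rs)\,p',
\qquad
p'=\begin{pmatrix}1-\eta s&0\\ \eta/R&\alpha/(1-\eta s)\end{pmatrix}.
\]
We substitute $t=R\alpha s/(1-\eta s)$ in the definition of $A$, and get
\begin{equation}\label{bent}
A\phi(xp)=|R|^{1/2}\int_{k_1}\psi\Big(-\frac{R\alpha s}{1-\eta s}\Big)\,
h_x(s;\alpha,\eta)\,ds,
\end{equation}
where
\[
h_x(s;\alpha,\eta)=\frac{|\alpha|}{|1-\eta s|^2}\;
b\Big(\frac{\alpha s}{1-\eta s}\Big)\,\phi(xn(Rs)p').
\]
For small $\delta$, the amplitude $h_x$ is supported in $\{|s_v|\le2\delta\}$, and there $p'\in U$. Its derivatives of order at most $3[F:\bQ]$ in the archimedean components of $(\alpha,\eta)$ are $O(\phi^*(xn(Rs)))$. In the non-archimedean components it is locally constant, uniformly in all parameters. We need no smoothness in $s$.

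Let $\omega(\alpha,\eta)$ be a fixed smooth probability density supported in the above range. Since the measure on $X$ is invariant,
\[
\|A\phi\|_{L^4}^4=\int_XJ(x)\,dx,
\qquad
J(x)=\iint\omega(\alpha,\eta)\,|A\phi(xp)|^4\,d\alpha\,d\eta .
\]
We show that $J(x)\ll|R|^\eps$ for every $x$.

\subsubsection{Expanding the fourth power}
Inserting \eqref{bent} into $J(x)$ introduces four variables $s_1,\dots,s_4$. Put
\[
\Delta_1=s_1+s_2-s_3-s_4,\qquad \Delta_2=s_1s_2-s_3s_4 .
\]
Clearing denominators, one checks that
\[
\frac{\alpha s_1}{1-\eta s_1}+\frac{\alpha s_2}{1-\eta s_2}
-\frac{\alpha s_3}{1-\eta s_3}-\frac{\alpha s_4}{1-\eta s_4}
=\Delta_1\xi_1+\Delta_2\xi_2,
\]
where
\[
\xi_1=\frac{\alpha(1-\eta^2s_1s_2)}{\prod_i(1-\eta s_i)},\qquad
\xi_2=\frac{\alpha(\eta^2(s_1+s_2)-2\eta)}{\prod_i(1-\eta s_i)} .
\]
When all $s_i$ vanish, $(\xi_1,\xi_2)=(\alpha,-2\alpha\eta)$. So for small $\delta$ the pair $(\xi_1,\xi_2)$ is a system of coordinates on the support of $\omega$, uniformly in the $s_i$. In these coordinates the integral over $(\alpha,\eta)$ is the Fourier transform of a smooth function at the point $(R\Delta_1,R\Delta_2)$. Therefore
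\begin{equation}\label{J-bound}
J(x)\ll|R|^2\int_{|s_{i,v}|\le2\delta}\mathcal K_R(s)
\prod_{i=1}^4\phi^*(xn(Rs_i))\,ds_i ,
\end{equation}
where $\mathcal K_R(s)=\prod_{v\in S_1}(1+|R_v\Delta_{1,v}|+|R_v\Delta_{2,v}|)^{-3}$.

\subsubsection{A volume estimate}
Put $P=R/H$, so that $\mathcal K_R\le\mathcal K_P$. The function $\mathcal K_P$ changes by a bounded factor when one of the $s_i$ moves within a box with radii $|P_v|^{-1}$. By \eqref{hyp}, the average of $\phi^*(xn(Rs))$ over such a box is $O(|H|^{-1/2})$. Hence \eqref{J-bound} gives
\[
J(x)\ll|P|^2\int_{|s_{i,v}|\ll1}\mathcal K_P(s)\,ds .
\]
This integral is a product over the places. At each place we use the identity
\[
\Delta_2-s_3\Delta_1=(s_1-s_3)(s_2-s_3)
\]
and the coordinates $s_3$, $s_1-s_3$, $s_2-s_3$, $\Delta_1$. They show that the set where $|\Delta_1|,|\Delta_2|\le r$ has measure $O(r^2\log(2+1/r))$. Summing over dyadic $r\ge|P_v|^{-1}$, we see that the local factor is $O(|P_v|^{-2}\log(2|P_v|))$. Thus $J(x)\ll\prod_v\log(2|R_v|)\ll|R|^\eps$. \qed

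\section{Triple product $L$-functions}\label{sec-triple}

\subsection{The period formula}
Suppose that $L(\haf,\pi_1\otimes\pi_2\otimes\pi)\ne0$. By a theorem of Harris and Kudla \cite{HK}, there is a quaternion algebra $B$ to which the three representations transfer, and on which their trilinear period is not identically zero. The algebra $B$ is unramified outside $S$, so there are finitely many possibilities for it. We may therefore regard $B$ as fixed. We keep the same letters for the transferred representations.

Let $\varphi_1\in\pi_1$, $\varphi_2\in\pi_2$ and $\varphi\in\pi$ be factorizable smooth vectors whose components outside $S$ are spherical unit vectors. We normalize the local inner products so that their product is the inner product of $L^2(X)$. Ichino's formula \cite{Ic} states that
\begin{equation}\label{ichino}
\Big|\int_X\varphi_1\varphi_2\bar\varphi\Big|^2
=c\;\frac{L^S(\haf,\pi_1\otimes\pi_2\otimes\pi)}{L^S(1,\Ad\pi)}
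\prod_{v\in S}\cI(\varphi_{1,v},\varphi_{2,v},\varphi_v),
\end{equation}
where $c>0$ depends only on $F,S,B,\pi_1,\pi_2$ and the measures. In particular, none of the local forms $\cI$ is identically zero.

\subsection{Proof of Theorem \ref{thm-1}}\label{sec-proof-1}
Let $\phi_i\in\pi_i$ be the fixed vector which is spherical outside $S$ and has the component $u_i$ at each $v\in S$. We apply Lemma \ref{lem-test} to $\tau=\pi_v$ for each $v\in S$, and obtain $\sigma_v$, $W_v$ and $A_v$.

Let $S_1$ be the set of places with $C(\pi_v)>C_0$. We may assume that $S_1$ is not empty, since otherwise $C(\pi)$ is bounded and the convexity bound suffices. Put $\sigma=\prod\sigma_v$, $A=\prod A_v$ and $C=C(\pi)$. Then $|R|\asymp C^{1/3}$.

Let $\varphi\in\pi$ be the unit vector with components $W_v$ for $v\in S$, and consider the period
\begin{equation}\label{period}
\mathcal P=\int_XA\phi_1\cdot\sigma A\phi_2\cdot\bar\varphi .
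\end{equation}
The functions $\phi_i$ and all their derivatives are bounded. By H\"older's inequality and Proposition \ref{prop-L4} with $H=1$,
\[
|\mathcal P|\le\|A\phi_1\|_{L^4}\,\|A\phi_2\|_{L^4}\,\|\varphi\|_{L^2}\ll C^\eps .
\]
Now \eqref{ichino}, \eqref{edge} and Lemma \ref{lem-test}(2) give
\[
L(\haf,\pi_1\otimes\pi_2\otimes\pi)\ll C^{2/3+\eps}|\mathcal P|^2\ll C^{2/3+\eps}.
\]
This proves the theorem. \qed

\section{Rankin--Selberg and standard $L$-functions}\label{sec-RS}

In this section $\mathbf G=PGL_2$, and $\mathbf B$ is its upper triangular subgroup. We write $F_S=\prod_{v\in S}F_v$ and $K^S=\prod_{v\notin S}K_v$.

\subsection{The Eisenstein series}
We define a Schwartz function $\Phi=\otimes\Phi_v$ on $\bA^2$. For $v\notin S$, it is the indicator function of $\fo_v^2$. For $v\in S$, choose $\vartheta\in C_c^\infty(F_v^\times)$ with $\int\vartheta\,d^\times c=1$, and put
\[
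\Phi_v(c,d)=\int\Phi'_v(c,e)\,\psi(de)\,de,\qquad
\Phi_v'(c,e)=\vartheta(c)\,|ce|^{-1/2}u(ce).
\]
The symplectic Fourier transform
\[
\hat\Phi_v(c,d)=\iint\Phi_v(c',d')\,\psi(c'd-cd')\,dc'\,dd'
\]
is given by the same formula, with the two arguments of $\Phi'_v$ interchanged. Hence for $v\in S$ both $\Phi_v$ and $\hat\Phi_v$ vanish unless $c$ lies in a fixed compact subset of $F_v^\times$. In particular, $\Phi(0)=\hat\Phi(0)=0$.

For $g\in GL_2(\bA)$, put
\[
\Theta_\Phi(g)=|\det g|^{1/2}\sum_{\xi\in F^2}\Phi(\xi g),\qquad
E(g,s)=\int_{F^\times\backslash\bA^\times}\Theta_\Phi(zg)\,|\det zg|^s\,d^\times z .
\]
Poisson summation gives $\Theta_\Phi(g)=\Theta_{\hat\Phi}(g/\det g)$. The function $E(g,s)$ is the Eisenstein series of the Godement section of $\Phi$, and it is entire in $s$. We write $E=E(\cdot,0)$.

At $v\in S$, the local section $f_v\in I(1)$ satisfies
\[
f_v(\w n(t))=\int\Phi_v(z,zt)\,|z|\,d^\times z=\int|y|^{-1/2}u(y)\,\psi(ty)\,dy .
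\]
By \eqref{jacquet}, its Kirillov function is $u$.

We take $\pi_2=1\boxplus1$ and $\phi_2=E$. For the first bound of Theorem \ref{thm-2}, $\phi_1\in\pi_1$ is the cusp form of Section \ref{sec-proof-1}. For the second we take $\pi_1=1\boxplus1$ and $\phi_1=E$, so that $L(s,\pi_1\otimes\pi)=L(s,\pi)^2$.

By Lemma \ref{lem-MV}, Lemma \ref{lem-test} applies at every $v\in S$. We define $S_1,\sigma,A$ and $\mathcal P$ as in Section \ref{sec-proof-1}, with one change of normalization. The Whittaker function of $\varphi$ is now the product of those of the $W_v$, $v\in S$, and of the spherical Whittaker functions equal to $1$ at the identity.

Rankin--Selberg theory (see \cite{J}, \cite{MV}) gives
\[
\|\varphi\|_{L^2}^2=c\,L^S(1,\Ad\pi),\qquad
\mathcal P=c'\,L^S(\haf,\pi_1\otimes\pi)\prod_{v\in S}\Psi(A_vu,\sigma_vA_vf_v,W_v),
\]
with non-zero constants $c,c'$ independent of $\pi$. By \eqref{edge} and Lemmas \ref{lem-MV} and \ref{lem-test},
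\begin{equation}\label{RS-lower}
\|\varphi\|_{L^2}\ll C^\eps,\qquad
L(\haf,\pi_1\otimes\pi)\ll C^{1/3}\,|\mathcal P| .
\end{equation}

\subsection{Decomposition by height}
Let $\w_S$ equal $\w$ at the places of $S$ and $1$ elsewhere. Every $g\in\mathbf G(\bA)$ whose components at $S$ lie in the open Bruhat cell can be written as
\begin{equation}\label{coords}
g=n(x)\,a(y)\,\w_S\,n(t)\,\kappa,\qquad
x\in\bA,\quad y\in\bA^\times,\quad t\in F_S,\quad \kappa\in K^S .
\end{equation}
Here $|y|$ and $t$ are determined by $g$.

Let $Y\gg1$. By a \emph{piece of height} $Y$ we mean an incomplete Eisenstein series
\[
E_Y(g)=\sum_{\gamma\in\mathbf B(F)\backslash\mathbf G(F)}f(\gamma g),
\qquad f(g)=|y|^{1/2}\,h(|y|/Y,t).
\]
Here $f$ vanishes outside the set \eqref{coords}, and $h$ belongs to a fixed bounded subset of $C_c^\infty(\bR_{>0}\times F_S)$.

We claim that $E$ is a sum of translates of such pieces. Choose a smooth function $\rho$ on $\bR_{>0}$ which vanishes for $y\le1/2$ and satisfies $\rho(y)+\rho(1/y)=1$. By Poisson summation,
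\[
E(g)=\int_{F^\times\backslash\bA^\times}\Theta_{\Phi+\hat\Phi}(zg)\,\rho(|\det zg|)\,d^\times z
=\sum_{\gamma\in\mathbf B(F)\backslash\mathbf G(F)}f^+(\gamma g).
\]
The function $f^+$ vanishes outside the set \eqref{coords}, and on that set
\[
f^+(g)=|y|^{1/2}\sum_{(\fm,S)=1}\frac1{N\fm}\int_{F_S^\times}
(\Phi_S+\hat\Phi_S)(z,zt)\,\rho\Big(\frac{|y||z|^2}{N\fm^2}\Big)\,|z|\,d^\times z .
\]
The variable $z$ is confined to a compact set. So $|y|^{-1/2}f^+$ vanishes for small $|y|$. It is a Schwartz function of $t$ with seminorms $O(\log(2+|y|))$, and the same holds for its derivatives in $\log|y|$.

We now apply a dyadic partition of unity in $|y|$, and a partition into unit boxes in the archimedean components of $t$. This gives
\begin{equation}\label{pieces}
E=\sum_Y\sum_jc_{Y,j}\,n(t_j)E_{Y,j},\qquad
\sum_j|c_{Y,j}|\,\|n(t_j)\|\ll\log(2+Y).
\end{equation}
Here $Y\gg1$ runs over powers of $2$, and $E_{Y,j}$ is a piece of height $Y$. The sum of the absolute values is dominated by a convergent Eisenstein series, which has moderate growth. Since $\varphi$ decays rapidly, we may insert \eqref{pieces} into $\mathcal P$ and integrate term by term.

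\subsection{Two bounds for a piece}

\begin{lemma}\label{lem-pieces}
Let $E_Y$ be a piece of height $Y$.
\begin{enumerate}
\item If $Y\le|R|$, then $\|AE_Y\|_{L^4}\ll|R|^\eps$.
\item Let $\phi$ be the cusp form $\phi_1$ or a piece of any height. For all $g_1,g_2\in\mathbf G(F_S)$,
\[
\int_Xg_1A\phi\cdot g_2AE_Y\cdot\bar\varphi\ll(C\|g_2\|)^\eps\,(|R|/Y)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $H$ as in Proposition \ref{prop-L4}, with $|H|\asymp Y$. We verify \eqref{hyp}, up to a constant factor. If $U$ is small, then
\[
E_Y^*(g)\ll Y^{1/2}\,\#\{\gamma\in\mathbf B(F)\backslash\mathbf G(F):\ \gamma g\in\mathcal D\},
\]
where $\mathcal D$ is the set of elements \eqref{coords} with $|y|\asymp Y$ and $t$ in a fixed compact set. For each $\gamma$, the set of $t'\in k_1$ with $\gamma gn(t')\in\mathcal D$ has bounded measure. So it suffices to show that only $O(1)$ classes $\gamma$ contribute to the integral in \eqref{hyp}. For these classes, the coordinates of $\gamma g$ satisfy
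\[
|y|\asymp Y,\qquad |t_v|\ll|H_v|\quad(v\in S_1),\qquad |t_v|\ll1\quad(v\in S\setminus S_1).
\]

Let $\gamma,\gamma'$ be two distinct such classes, with coordinates $(y,t)$ and $(y',t')$. The lower left entry $c$ of $\gamma'\gamma^{-1}$ is non-zero, so $|c^2/\det(\gamma'\gamma^{-1})|=1$ by the product formula. Computing this quantity from $\gamma'\gamma^{-1}=(\gamma'g)(\gamma g)^{-1}$, we find that it is at most $|t-t'|^2/|yy'|$. Hence
\[
\prod_{v\in S_1}|t_v-t_v'|\gg Y\asymp|H| .
\]
The range of $t$ can therefore be covered by $O(1)$ boxes, each of which accounts for at most one class.

(2) Write out the integral defining $AE_Y$, and translate the variable on $X$ by $g=(g_2n(t))^{-1}$. The weight $|R|^{-1/2}|b(t/R)|$ has integral $O(|R|^{1/2})$, and $b$ decays rapidly. So it suffices to prove that
\begin{equation}\label{unfold-bound}
\int_Xg'A\phi\cdot E_Y\cdot\overline{g\varphi}\ll(C\|g\|)^\eps\,Y^{-1/2}
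\qquad\text{for all }g,g'\in\mathbf G(F_S).
\end{equation}

Unfolding $E_Y$, we obtain the integral over $N(\bA)\backslash\mathbf G(\bA)$ of $f$ times the Whittaker functions of the other two factors. On the support of $f$, the Iwasawa height $\mathrm{ht}$ is of order $Y$. Thus $|f|\ll Y^{-1/2}\,\mathrm{ht}^{1+\eps}$.

Suppose first that $\phi=\phi_1$. We take absolute values and factor the integral. The places outside $S$ contribute
\[
\sum_{(\fm,S)=1}|\lambda_{\pi_1}(\fm)\lambda_\pi(\fm)|\,N\fm^{-1-\eps}\ll C^\eps,
\]
by \eqref{edge} and the Cauchy--Schwarz inequality. Let $W_S=\otimes_{v\in S}W_v$, and let $W'$ be the component of $\phi$ at $S$. The Kirillov norm is invariant. So, again by Cauchy--Schwarz, the places in $S$ contribute
\[
\ll\|AW'\|\cdot\sup_{\kappa\in\prod_{v\in S}K_v}\big\||y|^\eps\,\kappa gW_S\big\| .
\]
The first factor is bounded, by \eqref{vR}. By H\"older's inequality, the second is at most $\sup_\kappa\||y|\,\kappa gW_S\|^\eps$. Multiplication by $|y|$ is controlled by a Sobolev norm, because $n(x)$ acts by $\psi(xy)$. Hence the second factor is $\ll(C\|g\|)^{O(\eps)}$, by Lemma \ref{lem-test}(3). This proves \eqref{unfold-bound} for $\phi_1$.

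Now let $\phi$ be a piece of height $Y'$, with profile
\[
h(y,t)=\frac1{2\pi i}\int_{(1)}\tilde h(s,t)\,y^s\,ds .
\]
Then $\phi$ is a contour integral of Eisenstein series. After a shift of the contour, its Whittaker function is
\[
\frac1{2\pi i}\int_{(0)}\frac{Y'^{\,-s}}{\zeta_F^S(1+2s)}\;W_s^\circ\otimes W'_s\,ds .
\]
Here $W_s^\circ$ is the normalized spherical Whittaker function of $I(|\cdot|^s)$ outside $S$. The vector $W_s'$ is given by \eqref{jacquet}, with $f(\w n(t))=\tilde h(s,t)$.

For $s\in i\bR$ the Hecke eigenvalues of $W_s^\circ$ are bounded by the divisor function. The operator $A$ multiplies $W_s'$ by $\prod_{v\in S_1}|R_v|^{1/2}\beta(R_v(y_v-1))$. So $\|AW_s'\|$ decays rapidly in $s$, uniformly in $R$. Finally, $1/\zeta_F^S(1+2s)$ grows at most polynomially on this line. We apply the previous estimate to each $s$ and integrate.
\end{proof}

\subsection{Proof of Theorem \ref{thm-2}}
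By \eqref{RS-lower}, it suffices to show that $\mathcal P\ll C^\eps$. Note that $A$ commutes with the elements $n(t_j)$.

Let $\phi_1$ be cuspidal. We expand $\phi_2$ by \eqref{pieces}. For $Y\le|R|$ we use H\"older's inequality, together with Proposition \ref{prop-L4} for $\phi_1$ and Lemma \ref{lem-pieces}(1) for the piece. For $Y>|R|$ we use Lemma \ref{lem-pieces}(2). This gives
\[
\mathcal P\ll C^\eps\sum_Y\log(2+Y)\,\min(1,|R|/Y)^{1/2}\ll C^\eps ,
\]
and proves the first bound.

If $\phi_1=E$, we expand both $\phi_1$ and $\phi_2$. When both heights are at most $|R|$, we use H\"older's inequality and Lemma \ref{lem-pieces}(1). Otherwise we use Lemma \ref{lem-pieces}(2), with the higher piece in the role of $E_Y$. Thus
\[
\mathcal P\ll C^\eps\sum_{Y'\le Y}\log^2(2+Y)\,\min(1,|R|/Y)^{1/2}\ll C^\eps .
\]
Hence $L(\haf,\pi)^2\ll C^{1/3+\eps}$, which is the second bound. \qed

\appendix
\section{Asymptotics of the local integral}\label{app}

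Here we prove Lemma \ref{lem-test}.

\subsection{Bounded conductor}
Suppose that $\cI$ is not identically zero for $\tau$. The translates of $u_i$ span a dense subspace of $\tau_i$. By \eqref{unique} and the invariance of $\ell$, there are $\sigma\in G$ and a $K$-finite vector $W\in\tau$ with $\cI(u_1,\sigma u_2,W)\ne0$. This settles any finite set of representations $\tau$. In particular it settles the case of compact $G$, where $\tau$ must occur in the finite-dimensional space $\tau_1\otimes\tau_2$.

Let $G$ be split, and let $C_0$ be any constant. The representations with $C(\tau)\le C_0$ consist of finitely many square-integrable ones and finitely many compact families of principal series, unitary or complementary. For the latter, $\cI$ is never identically zero, by Lemma \ref{lem-MV}.

Each family is realized on a fixed space of functions on $K$, with an inner product which depends continuously on the parameter. By \eqref{decay}, $\cI(u_1,\sigma u_2,W)$ is then continuous in the parameter. By compactness, finitely many pairs $(\sigma,W)$ give a uniform lower bound.

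From now on $G$ is split and $C(\tau)$ is large. We will take for $W$ a multiple of the function $v_R$ of \eqref{vR}, viewed as a vector in $\tau$. We use the variable $s=R(y-1)$.

\subsection{The lower unipotent subgroup}

\begin{lemma}\label{lem-lower}
One can attach to $\tau$ an element $Q\in k^\times$, with $|Q|\asymp C(\tau)$, such that the following holds. Fix $z\in k$. Let $\tau$ and $R$ vary so that $|R|\to\infty$ and $R^3/Q\to0$. Then
\begin{align*}
\|\bar n(Rz/Q)v_R-v_R\|&\to0&&\text{in $\tau_1$ and $\tau_2$},\\
\|\bar n(Rz/Q)v_R-\psi(Rz/y)v_R\|&\to0&&\text{in $\tau$}.
\end{align*}
For large $|R|\le|Q|^{1/3}$, every fixed Sobolev norm of $v_R$ is $\ll|Q|^{O(1)}$ in all three representations.
\end{lemma}

\subsubsection{Archimedean places}
For $Z\in\mathfrak{sl}_2(k)$, let $D_Z$ and $\bar D_Z$ be the derivatives $\partial/\partial t$ and $\partial/\partial\bar t$ of the action of $\exp(tZ)$ at $t=0$. For $k=\bR$, both denote the ordinary derivative. The adjoint of $D_Z$ is $-\bar D_Z$.

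Let $\mathsf e=\mat0100$, $\mathsf f=\mat0010$ and $\mathsf h=\operatorname{diag}(\frac12,-\frac12)$. In the Kirillov model $D_{\mathsf e}=2\pi iy$ and $D_{\mathsf h}=y\partial_y$. The Casimir operator $D_{\mathsf h}^2-D_{\mathsf h}+D_{\mathsf e}D_{\mathsf f}$ acts by a scalar, which we write as $-4\pi^2Q$. Then $Q\in k$, and $|Q|\asymp C(\tau)$ when $C(\tau)$ is large. Solving for $D_{\mathsf f}$, we get
\begin{equation}\label{Df}
D_{\mathsf e}=2\pi i\Big(1+\frac sR\Big),\qquad
D_{\mathsf h}=(R+s)\partial_s,\qquad
D_{\mathsf f}=\frac{2\pi iQ}y+\frac{D_{\mathsf h}-D_{\mathsf h}^2}{2\pi iy}.
\end{equation}
The operators $\bar D$ are given by the same formulas with $s,y,R,Q$ conjugated. The formulas also hold in $\tau_1$ and $\tau_2$, with fixed constants in place of $Q$. They imply the claim on Sobolev norms.

Let $L$ be the generator of the real one-parameter group $r\mapsto\bar n(rRz/Q)$. In $\tau_i$, formula \eqref{Df} shows that $\|Lv_R\|\to0$. This proves the first limit.

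In $\tau$, put $w_r=\psi(rRz/y)v_R$ for $0\le r\le1$. The functions $|R|^{-1/2}w_r$ have bounded derivatives in $s$. The first term of $D_{\mathsf f}$, together with its analogue for $\bar D_{\mathsf f}$ when $k=\bC$, contributes exactly $\partial_rw_r$ to $Lw_r$. The remaining terms carry the factor $R^3/Q$ or its conjugate. So $\|Lw_r-\partial_rw_r\|\to0$, uniformly in $r$. Integrating the derivative of $\bar n(-rRz/Q)w_r$ over $0\le r\le1$, we obtain the second limit.

\subsubsection{Non-archimedean places}\label{sec-nonarch}
We use the identity
\begin{equation}\label{commute}
\bar n(z)n(x)=n(x/e)\,a(e^{-2})\,\bar n(z/e),\qquad e=1+xz .
\end{equation}
In $\tau_i$, the vector $v_R$ is an integral of vectors $n(x)u$ with $|x|\ll|R|$. Suppose that $|zR^2|$ is sufficiently small. Then $\bar n(z/e)$, $a(e^{-2})$ and $n(x/e-x)$ all fix $u$, and so $\bar n(z)$ fixes $v_R$. This proves the first limit.

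We turn to $\tau$. Let $\fp=\varpi\fo$ be the maximal ideal, let $\fp^c$ be the conductor of $\tau$, and put $r=\lfloor c/3\rfloor$. We may assume that $\psi$ has conductor $\fo$, since changing $\psi$ amounts to conjugation by a fixed diagonal matrix. Let $\mathcal V\subset\tau$ be the space of Kirillov functions supported on $\fo^\times$ and invariant under $1+\fp^r$.

Let $\mu$ be a character of conductor exponent at most $r$. Since $2r<c$, the twist $\tau\otimes\mu$ has conductor $\fp^c$ and trivial $L$-factor. This is clear for principal and special series; for supercuspidals see \cite[Proposition 3.4]{Tu}. By the local functional equation \cite{JL}, the element $\sigma_0=\mat01{\varpi^c}0$ takes $\mu1_{\fo^\times}$ to a multiple of $\mu^{-1}1_{\fo^\times}$. Thus $\sigma_0$ preserves $\mathcal V$.

The group $n(\fp^{-r})$ acts on $\mathcal V$ through the distinct characters $x\mapsto\psi(xy)$, $y\in\fo^\times/(1+\fp^r)$. Its eigenvectors are the indicator functions of the cosets. Conjugating by $\sigma_0$, we see that $\bar n(\fp^{c-r})$ also acts on $\mathcal V$, through characters $z\mapsto\psi(Qz)$ with $Q\in\varpi^{-c}\fo^\times$.

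The subgroups $n(\fo)$, $\bar n(\fp^c)$ and $a(1+\fp^r)$ act trivially on $\mathcal V$. Since $c\ge3r$, formula \eqref{commute} shows that the actions of $n(\fp^{-r})$ and $\bar n(\fp^{c-r})$ commute. Hence $1_{1+\fp^r}$ is an eigenvector of $\bar n(\fp^{c-r})$, and we define $Q$ by its eigencharacter. Translating by $a(\fo^\times)$, we conclude that
\[
(\bar n(z)W)(y)=\psi(Qz/y)\,W(y)\qquad\text{for }W\in\mathcal V,\ z\in\fp^{c-r}.
\]
So the second expression in the lemma is eventually zero. These invariance properties also show that the level of $v_R$ is polynomial in $|Q|$, which gives the claim on Sobolev norms. \qed

\subsection{Matrix coefficients of the fixed representations}
For $Z=\mat{Z_0}{Z_+}{Z_-}{-Z_0}$, put
\[
\|Z\|_R=|Z_+/R|+|Z_0R|+|Z_-R^2| .
\]

\begin{lemma}\label{lem-decay}
Let $|R|$ be large, let $Z$ be nilpotent, and let $Z'=\Ad(g)Z$. If $\|Z\|_R,\|Z'\|_R\le1$, then in $\tau_1$ and $\tau_2$ we have, for every $j\ge0$,
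\[
\langle gv_R,v_R\rangle\ll_j(1+|Z_+-Z'_+|)^{-j}.
\]
\end{lemma}

\begin{proof}
Let $k$ be archimedean. By \eqref{Df},
\[
D_Z=2\pi iZ_++L,\qquad \bar D_{Z'}=2\pi i\overline{Z'_+}+L',
\]
where $L$ and $L'$ are differential operators in $s$. Their coefficients are bounded on $|s|\le1$, with all derivatives. Since $gD_Z=D_{Z'}g$, we have
\[
2\pi i(Z'_+-Z_+)\langle gv,v'\rangle=\langle gLv,v'\rangle+\langle gv,L'v'\rangle .
\]
We start from $v=v'=v_R$ and iterate. All the vectors which appear have bounded norm, and the claim follows.

Let $k$ be non-archimedean, and suppose that $\|Z\|_R$ is sufficiently small. Then
\[
1+Z=\bar n(Z_-/e)\,a(e^2)\,n(Z_+/e),\qquad e=1+Z_0 .
\]
By Section \ref{sec-nonarch}, this element acts on $v_R$ by the scalar $\psi(Z_+/e)=\psi(Z_+)$. Apply this to $tZ$ and $tZ'$, where $t$ lies in a small fixed ideal. If $\langle gv_R,v_R\rangle\ne0$, we get $\psi(tZ_+)=\psi(tZ'_+)$ for all such $t$. Hence $|Z_+-Z'_+|\ll1$.
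\end{proof}

\subsection{Proof of Lemma \ref{lem-test}}
Put $\sigma=\mat0Q10$. We claim the following. Let $\tau$ and $R$ vary so that
\begin{equation}\label{regime}
|Q|\to\infty,\qquad |R|\ge|Q|^{1/4},\qquad R^3/Q\to0 .
\end{equation}
Then, with a constant $c>0$ depending on the Haar measure,
\begin{equation}\label{limit}
|Q/R|\;\cI(v_R,\sigma v_R,v_R)\longrightarrow c\,\Big(\int_k\beta^3\Big)^2 .
\end{equation}

This implies the lemma. Indeed, it follows that there is a $\delta>0$ such that $|\cI|\gg|R/Q|$ whenever $|Q|$ is large and $|Q|^{1/4}\le|R|\le\delta|Q|^{1/3}$. Otherwise we could extract a sequence which satisfies \eqref{regime} and violates \eqref{limit}. We take $|R|$ as large as possible in this range and put $W=v_R/\|v_R\|$. Then (1) and (2) hold, and (3) follows from Lemma \ref{lem-lower}.

To prove the claim, write $\cI=\int_Gm_1m_2\overline{m_3}$, where the $m_i$ are the three matrix coefficients. We use the coordinates
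\[
g(x,y,z)=\bar n(Rz/Q)\,a(1+y/R)\,n(Rx),\qquad dg=c\,|R/Q|\,dx\,dy\,dz .
\]

\subsubsection{Localization}
Represent $g$ by a matrix $\mat abcd$ whose determinant $\Delta$ satisfies $|\Delta|\asymp1$. (In this paragraph $a,b,c,d$ denote matrix entries.) Then
\[
\Ad(g)\mathsf f=\frac1\Delta\mat{bd}{-b^2}{d^2}{-bd},\qquad
\Ad(g)\mathsf e=\frac1\Delta\mat{-ac}{a^2}{-c^2}{ac},\qquad
\sigma^{-1}g\sigma=\mat d{Qc}{b/Q}a .
\]
Let $M=M(g)\ge1$ be the least number such that
\begin{align}
|b|^2&\le M\big(|R|^2+|b^2/R|+|bdR|+|dR|^2\big),\label{ineq-1}\\
|a^2-\Delta|&\le M\big(|R|^{-1}+|a^2/R|+|acR|+|cR|^2\big),\label{ineq-2}
\end{align}
and such that the same two inequalities hold with $(d,Qc,b/Q,a)$ in place of $(a,b,c,d)$. We apply Lemma \ref{lem-decay} to $g$ and to $\sigma^{-1}g\sigma$, taking for $Z$ the largest permitted multiples of $\mathsf f$ and $\mathsf e$. Since the $m_i$ are bounded, we get
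\begin{equation}\label{M-decay}
m_1(g)m_2(g)\ll_jM(g)^{-j}.
\end{equation}

Suppose that $M\le|R|^{1/4}$. From \eqref{ineq-1} and its companion,
\[
|b|\ll M|R|(1+|d|),\qquad |Qc|\ll M|R|(1+|a|).
\]
As $|Q|\ge|R|^3$, inequality \eqref{ineq-2} now gives
\[
|a^2-\Delta|\ll M^3(1+|a|)^2/|R| .
\]
Hence $|a|\asymp1$, and in the same way $|d|\asymp1$. Since $g=\bar n(c/a)\,a(a^2/\Delta)\,n(b/a)$, we conclude that $g=g(x,y,z)$ with $|x|,|y|,|z|\ll M^3$. Therefore, on the set where $M\le|R|^{1/4}$,
\begin{equation}\label{dominant}
m_1m_2\overline{m_3}\ll_j(1+|x|+|y|+|z|)^{-j}.
\end{equation}

On the complementary set, the integrand is $O_j(|Q|^{-j})$ for every $j$, by \eqref{M-decay} and \eqref{regime}. It is also $\ll|Q|^{O(1)}\Xi^{9/4}$, by \eqref{decay}. A weighted geometric mean of these two bounds is $O(|Q|^{-2}\,\Xi^{17/8})$. So this set contributes $O(|Q|^{-2})$ to $\cI$, which is negligible.

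\subsubsection{The leading term}
Fix $x,y,z$, and put $p_y(s)=\beta(s+y)\beta(s)$. Note that
\[
\sigma^{-1}g(x,y,z)\sigma=n(Rz)\,a(1+y/R)^{-1}\,\bar n(Rx/Q).
\]
The factors $\bar n$ are handled by Lemma \ref{lem-lower}, and the others act explicitly in the Kirillov model. At $g=g(x,y,z)$ we obtain
\begin{align*}
\psi(-Rx)\,m_1(g)&\to\int\psi\big(x(s+y)\big)\,p_y(s)\,ds,\\
\psi(-Rz)\,m_2(g)&\to\int\psi(zs)\,p_{-y}(s)\,ds,\\
\psi(-Rx-Rz)\,m_3(g)&\to\int\psi\big(x(s+y)-zs\big)\,p_y(s)\,ds .
\end{align*}
The oscillating factors cancel in $m_1m_2\overline{m_3}$. The integrand tends to zero uniformly on the set where $M>|R|^{1/4}$, so discarding this set does not change the pointwise limit. By \eqref{dominant}, we may pass to the limit under the integral sign.

Since $\beta$ is even, $p_{-y}(-s)=p_y(s)$. By Fourier inversion in $x$ and in $z$, the integral of the limit is
\[
\iint p_y(s)^2\,p_{-y}(-s)\,ds\,dy=\iint\beta(s+y)^3\beta(s)^3\,ds\,dy
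=\Big(\int_k\beta^3\Big)^2 .
\]
This proves \eqref{limit}, and with it Lemma \ref{lem-test}. \qed

\end{document}
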